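\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Dvp}{\mathsf{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\minor}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}

\title{Davenport Constants and Maximal Determinants}
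\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every irreducible zero-sum sequence over a finite spanning set of vectors in $\Z^d$ has length $O(d^9\Delta)$, where $\Delta$ is the largest absolute determinant of $d$ vectors from the set.
This closes the exponential gaps in the bounds of Kuhlmann, Oertel, and Wengiel for cubes.
The Davenport constant of $[-R,R]^d\cap\Z^d$ is $R^dd^{d/2}2^{o(d)}$, uniformly over all integers $R\geq1$, and that of $\{-1,1\}^d$ is $d^{d/2}2^{-d+o(d)}$.
We also improve the lower bounds, and thereby determine both constants up to a quasipolynomial factor in terms of Hadamard's maximal determinant.
For $R\geq d^5$, the factor is polynomial.
For integer programs with $d$ equations and bounds on the variables, we obtain the bound $O(d^9\Delta)$ both for the $\ell_1$-norm of Graver basis elements and for $\ell_1$-proximity.
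\end{abstract}

\section{Introduction}
\label{sec:Introduction}

Zero-sum sequences of lattice vectors occur in factorization theory \cite{BG14} and in integer programming, where they describe Hilbert and Graver bases \cite{Onn10}. A sequence is \emph{zero-sum free} if none of its nonempty subsequences has sum zero. A nonempty sequence with sum zero is \emph{irreducible} if all its proper subsequences are zero-sum free. For a finite set $\calX\subseteq\Z^d$, the \emph{Davenport constant} $\Dvp(\calX)$ is the largest length of an irreducible sequence with terms in $\calX$, or zero if there is none.

Our main examples are the integer cubes $\calQ_d(R):=[-R,R]^d\cap\Z^d$ and the sign cube $\calS_d:=\{-1,1\}^d$ in growing dimension. The upper bounds for both follow from a bound that holds for every $\calX$.

\paragraph{Integer cubes and maximal determinants.}
Plagne and Tringali \cite{PT15} used the Steinitz lemma to bound $\Dvp(\calQ_d(R))$ by about $(2dR)^d$. Lower bounds of order $d^{d/2}2^{-O(d)}$ for the sign cube go back to Alon and V\~u \cite{AV97}. Kuhlmann, Oertel, and Wengiel \cite[Theorem~1]{KOW26} recently proved, for polynomially bounded $R$, that
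\begin{align*}
2^{-o(d)}R^dd^{d/2}&\leq\Dvp(\calQ_d(R))\leq\bigl((2R+1)^{\lfloor d/2\rfloor}+(2R+1)^{\lceil d/2\rceil}\bigr)R^d(d+1)^{(d+1)/2},\\
2^{-o(d)}\frac{d^{d/2}}{2^{d-1}}&\leq\Dvp(\calS_d)\leq\bigl(2^{\lfloor d/2\rfloor}+2^{\lceil d/2\rceil}\bigr)\frac{(d+1)^{(d+1)/2}}{2^{d-1}}.
\end{align*}
The gaps are roughly $(2R+1)^{d/2}$ and $2^{d/2}$. They also observe that the Euclidean Steinitz estimate of \cite{Ope26} gives $\Dvp(\calQ_d(R))\leq(KR\sqrt d)^d$. The constant in that argument satisfies $K>2$, so the gap is still exponential.

We remove these exponential factors and improve the lower bounds as well. Let $H_d$ be the largest determinant of a $d\times d$ matrix with entries $\pm1$.

\begin{theorem}[Cubes and maximal determinants]
\label{thm:Cubes}
There is an absolute constant $C$ such that, for all sufficiently large $d$ and all integers $R\geq1$,
\begin{equation*}
d^{-C\log d\log\log d}\,R^dH_d\leq\Dvp(\calQ_d(R))\leq Cd^9R^dH_d
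\end{equation*}
and
\begin{equation*}
d^{-C\log d\log\log d}\,\frac{H_d}{2^{d-1}}\leq\Dvp(\calS_d)\leq Cd^9\frac{H_d}{2^{d-1}}.
\end{equation*}
If $R\geq d^5$, the first lower bound can be replaced by $R^dH_d/2$. The upper bounds hold for every $d\geq1$.
\end{theorem}

Hadamard's inequality gives $H_d\leq d^{d/2}$, with equality at Hadamard orders. Moreover, $H_d$ is nondecreasing, and the largest Hadamard order not exceeding $d$ is $d-O(d^{1/6})$; see \cite[Section~2]{BOS13}. Hence, uniformly over all integers $R\geq1$,
\begin{align*}
\log\Dvp(\calQ_d(R))&=\tfrac d2\log d+d\log R+O(d^{1/6}\log d),\\
\log\Dvp(\calS_d)&=\tfrac d2\log d-d\log2+O(d^{1/6}\log d).
\end{align*}
Thus both lower bounds of \cite{KOW26} are sharp up to subexponential factors. That paper notes that this would follow from a conjectured proximity bound. Our proof is unconditional.

For the lower bounds, we follow \cite{KOW26} in perturbing a matrix of large determinant until the maximal minors of an augmented matrix are coprime. We also use the watch list of primes of Nguyen and Wood \cite[Section~6]{NW22}. The difference is that we choose each column after seeing the previous ones. This requires far fewer changes and no surjectivity theorem for random matrices. For large $R$, the construction is related to the approximation of lattices by lattices with cyclic quotient \cite{PS87}.

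\paragraph{A determinant bound for arbitrary sets.}
Identify the lattice generated by $\calX$ with $\Z^r$, and let $\Delta=\Delta(\calX)$ be the largest absolute determinant of $r$ vectors of $\calX$. The Steinitz lemma bounds $\Dvp(\calX)$ by $d^{O(d)}\Delta$; compare \cite{EW20,LPSX20}. Lee, Paat, Stallknecht, and Xu \cite{LPSX21} obtain a bound polynomial in $d$ and $\Delta$ by counting distinct columns. With the column bound $O(d^2\Delta)$ of Pribytkova, Gribanov, Taletskii, and Moiseev \cite{PGTM26}, this approach gives $O(d^3\Delta^2)$. To our knowledge, the following is the first bound that is both polynomial in $d$ and linear in $\Delta$.

\begin{theorem}[Davenport constants of arbitrary sets]
\label{thm:General}
There is an absolute constant $C$ such that every finite $\calX\subseteq\Z^d$ with $d\geq1$ satisfies
\begin{equation*}
\Dvp(\calX)\leq Cd^9\Delta(\calX).
\end{equation*}
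\end{theorem}

The set $\{e_1,\ldots,e_d,-\Delta\one\}$ has Davenport constant $d\Delta+1$, so only the polynomial in $d$ can be improved. We have not optimized its degree. For the integer points of the Euclidean ball of radius $R\geq1$, the theorem gives $Cd^9R^d$. This is within a polynomial factor of the asymptotic value conjectured by Girard and Plagne \cite{GP25}.

The proof builds a random subsequence from polynomially many blocks with short sums, and shows by Fourier inversion that its sum vanishes with positive probability. The obstruction is a character that is close to one on all available blocks. We use such a character as an additional coordinate. This raises the rank by one but lowers $\Delta$, which permits an induction on $\Delta$.

The Fourier tools have well-known predecessors. Inversion is used for dense subset sums by Alon and Freiman \cite{AF88} and for existence proofs in high dimension by Kuperberg, Lovett, and Peled \cite{KLP17}; see \cite{CHMZ26} for recent subset-sum results in fixed dimension. Our greedy choice of blocks resembles the character argument for finite abelian groups in \cite[Section~1]{AGP94}, and Lemma~\ref{lem:Averaging} is in the spirit of Chang's lemma on large spectra \cite{Cha02}.

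\paragraph{Graver bases and proximity.}
Consider an integer program with $d$ equations, bounds on the variables, and maximal minors of absolute value at most $\Delta$. The argument of Eisenbrand and Weismantel \cite{EW20} gives $\ell_1$-proximity at most $d(2d+1)^d\Delta$ \cite{LPSX20}. Column counting again gives a polynomial bound that is quadratic in $\Delta$. Without upper bounds on the variables, sparsity reduces the dependence on $\Delta$ to $\Delta\log\Delta$ \cite{LPSX20}, and Kuhlmann and Xu \cite{KX26} prove sharp bounds for $d\leq2$. Our method gives the following.

\begin{corollary}[Graver norms and proximity]
\label{cor:Proximity}
Let $A\in\Z^{d\times s}$ have rank $d$, and let its $d\times d$ minors have absolute value at most $\Delta$. Then every Graver basis element of $A$ has $\ell_1$-norm $O(d^9\Delta)$. Moreover, let $x^*$ be an optimal vertex of $\min\{c^\top x:Ax=b,\ 0\leq x\leq u\}$, where $b,c,u$ are integral and $u$ may have infinite entries. If there is an integer feasible point, then some optimal integer solution $z$ satisfies $\|z-x^*\|_1=O(d^9\Delta)$.
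\end{corollary}

Section~\ref{sec:Preliminaries} collects the linear programming tools. Section~\ref{sec:Cubes} proves the lower bounds and derives all upper bounds from Theorem~\ref{thm:Balanced}, whose longer proof is given in Appendix~\ref{app:Balanced}.

\section{Determinants, Circuits, and Rounding}
\label{sec:Preliminaries}

We identify a finite sequence $A=(a_i)_{i\in I}$ of integer vectors with the matrix having these columns. For $V\subseteq I$, write $A_V:=(a_i)_{i\in V}$ and $\sigma(V):=\sum_{i\in V}a_i$. Logarithms without a subscript are natural, and all implied constants are absolute.

\paragraph{Determinants.}
Let $\Lambda(A)$ be the lattice generated by $A$, and let $r$ be its rank. Define $\Delta(A)$ as the largest index $[\Lambda(A):\Lambda(B)]$ over all \emph{bases} $B$, that is, all choices of $r$ linearly independent terms. For $r=0$ this is one. If $A$ has rank $r$ and its terms lie in $\Z^r$, then
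\begin{equation}
\label{eq:Index}
\Delta(A)=\frac{\max_B|\det B|}{[\Z^r:\Lambda(A)]}.
\end{equation}
Repeating or negating terms does not change $\Delta(A)$. Also $\Delta(A_V)\leq\Delta(A)$. Indeed, if a basis $B'$ of $A_V$ is extended to a basis $B$ of $A$, then $\Lambda(A_V)/\Lambda(B')$ embeds into $\Lambda(A)/\Lambda(B)$.

By multilinearity, \eqref{eq:Index}, and the classical correspondence between sign matrices and zero-one matrices,
\begin{equation}
\label{eq:CubeDeterminants}
\Delta(\calQ_d(R))=R^dH_d,\qquad\Delta(\calS_d)=\Delta(\{0,1\}^{d-1})=\frac{H_d}{2^{d-1}}.
\end{equation}
Here $\Lambda(\calS_d)$ consists of the vectors whose coordinates all have the same parity, so it has index $2^{d-1}$.

\paragraph{Circuits and balanced length.}
A \emph{circuit} of $A$ is a primitive integer kernel vector of minimal support. Each nonnegative vector in $\ker A$ is a nonnegative combination of nonnegative circuits; see \cite{Onn10}. Cramer's rule, in coordinates where $\Lambda(A)=\Z^r$, shows that every circuit $c$ satisfies
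\begin{equation}
\label{eq:Circuit}
\|c\|_1\leq(r+1)\Delta(A).
\end{equation}
Define the \emph{balanced length} of $A$ and a norm on the span of $A$ by
\begin{equation*}
\mu(A):=\max\{\|v\|_1:v\in[0,1]^I,\ Av=0\},\qquad\|x\|_A:=\min\{\|\lambda\|_1:\lambda\in\R^I,\ A\lambda=x\}.
\end{equation*}
Every term has $\|a_i\|_A\leq1$.

\begin{lemma}[Subsequences with short sum]
\label{lem:ShortSum}
For every $V\subseteq I$,
\begin{equation*}
\mu(A_V)\geq|V|-(r+1)\Delta(A)\|\sigma(V)\|_A.
\end{equation*}
\end{lemma}

\begin{proof}
Write $-\sigma(V)=A'\lambda$, where the columns of $A'$ are signed terms of $A$, $\lambda\geq0$, and $\|\lambda\|_1=\|\sigma(V)\|_A$. Decompose the kernel vector $(\one,\lambda)$ of $[A_V\mid A']$ into nonnegative circuits. Since circuits are integral, those that use a column of $A'$ have total coefficient at most $\|\lambda\|_1$. Discard them and apply \eqref{eq:Circuit}. What remains is a kernel vector of $A_V$ in $[0,1]^V$ with at least the stated $\ell_1$-norm.
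\end{proof}

\paragraph{Rounding and reordering.}
If $M$ is a real matrix with $k$ rows and $w\in[0,1]^V$, then each vertex of $\{x\in[0,1]^V:Mx=Mw\}$ has at most $k$ fractional coordinates. The minimum and the maximum of $\|x\|_1$ are both attained at vertices. We refer to passing to such a vertex as \emph{vertex rounding}. We also use the Steinitz lemma.

\begin{lemma}[Steinitz lemma, \cite{GS80}]
\label{lem:Steinitz}
For any norm on $\R^r$, a finite sequence of vectors of norm at most one with sum zero can be ordered so that all partial sums have norm at most $r$.
\end{lemma}

\section{Bounds for Cubes and General Sets}
\label{sec:Cubes}

\subsection{Lower Bounds}

We construct matrices with a one-dimensional kernel and a long primitive kernel vector. Recall Odlyzko's lemma \cite{Odl88}: if the coordinates of a random $b\in\F_p^n$ are independent and take no value with probability more than $\beta$, then $\Prob(b\in W)\leq\beta^k$ for every subspace $W$ of codimension $k$. It holds because, on $W$, some $n-k$ coordinates determine the others.

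We also use a weak form of Iwaniec's bound on Jacobsthal's function \cite{Iwa78}. There is an absolute constant $C_{\mathrm J}$ such that, for $\omega\geq1$, every set of at least $C_{\mathrm J}\omega^3$ consecutive integers contains one that is coprime to a given product of at most $\omega$ primes.

\begin{lemma}[Avoiding subspaces]
\label{lem:Sieve}
Let $\omega\geq1$, let $\calP$ be a set of at most $\omega$ primes, and let $W_p\subseteq\F_p^n$ be a subspace of codimension $k\geq1$ for each $p\in\calP$. Suppose that $T\geq C_{\mathrm J}\omega^3$, or that $k\geq2$ and $T\geq4\omega^{1/k}$. Then every product of $n$ sets of $T$ consecutive integers contains a vector whose reduction modulo $p$ lies outside $W_p$ for all $p\in\calP$.
\end{lemma}

\begin{proof}
In the first case, choose for each $p$ a nonzero linear form vanishing on $W_p$, and let $i(p)$ index its last nonzero coefficient. Choose the coordinates in order. To make all these forms nonzero, coordinate $i$ must avoid one residue class modulo each $p$ with $i(p)=i$. This is possible by the Chinese remainder theorem and Iwaniec's bound.

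In the second case, choose the vector uniformly at random. By Odlyzko's lemma, it fails with probability at most $\sum_{p\in\calP}(1/p+1/T)^k$. By Minkowski's inequality, the $k$-th root of this sum is at most
\begin{equation*}
\Bigl(\sum_pp^{-2}\Bigr)^{1/2}+\frac{\omega^{1/k}}T\leq\frac1{\sqrt2}+\frac14<1.\qedhere
\end{equation*}
\end{proof}

\begin{proposition}[Long primitive kernel vectors]
\label{prop:Lower}
Let $E=\{0,1\}$ or $E=[-R,R]\cap\Z$ for an integer $R\geq1$. For all $d$ exceeding an absolute constant, there is a matrix in $E^{d\times(d+1)}$ whose kernel is spanned by a primitive integer vector $c$ with
\begin{equation*}
\|c\|_1\geq d^{-O(\log d\log\log d)}\Delta(E^d).
\end{equation*}
If $R\geq d^5$, one can achieve $\|c\|_1\geq\Delta(E^d)/2$.
\end{proposition}

\begin{proof}
For $E=\{0,1\}$, put $R:=1$.

\emph{The column process.}
Let $n\leq d$, and start with $B_0\in E^{n\times n}$ satisfying $|\det B_0|=\Delta(E^n)$. For $j=1,\ldots,n$, we replace column $j$ of $B_{j-1}$ by an integer vector $b_j$ to obtain a nonsingular matrix $B_j$. Put $D_j:=|\det B_j|$. In step $n+1$, we append a column $b_{n+1}$. We maintain
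\begin{equation}
\label{eq:Invariant}
\rank_{\F_p}[b_1\ \cdots\ b_j]\geq j-1\qquad\text{for every prime }p.
\end{equation}
At the end, the maximal minors of $M:=[b_1\ \cdots\ b_{n+1}]$ therefore have greatest common divisor one. Its kernel is spanned by a primitive vector whose last coordinate is $D_n$.

The \emph{watch list} at step $j$ consists of the primes $p$ for which the span $W_p$ of $b_1,\ldots,b_{j-1}$ modulo $p$ has dimension $j-2$. These primes divide $D_{j-1}$, so there are at most $\log_2D_{j-1}$ of them. Each $W_p$ has codimension $k:=n-j+2$. Condition \eqref{eq:Invariant} holds if $b_j$ avoids all these subspaces.

For $j\leq n$, let $f\cdot x$ be the determinant of $B_{j-1}$ with column $j$ replaced by $x$. Choose $x^*\in E^n$ maximizing $|f\cdot x|$, and change the sign of $f$ if necessary so that $F:=f\cdot x^*>0$. Column $j$ of $B_{j-1}$ still lies in $E^n$, so $D_{j-1}\leq F\leq R\|f\|_1$.

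\emph{Large radii.}
Let $R\geq d^5$ and $n=d$. All columns will lie in $E^d$, so each watch list has at most $\omega:=d\log_2(dR)$ members. For large $d$, the integer $T:=\lceil C_{\mathrm J}\omega^3\rceil$ is at most $R/(2d)$. Apply Lemma~\ref{lem:Sieve} to the corner of $E^d$ whose $i$-th factor consists of the $T$ largest elements of $E$ if $f_i\geq0$, and of the $T$ smallest otherwise. This gives $D_j\geq(R-T)\|f\|_1\geq(1-\frac1{2d})D_{j-1}$. Any corner serves for $b_{d+1}$. Hence $D_d\geq\Delta(E^d)/2$.

\emph{Small radii: ordinary columns.}
Now let $R<d^5$ and $d/2\leq n\leq d$. All entries will have absolute value at most $d^7$. For large $d$, each watch list then has at most $8d\log_2d\leq d^2$ members.

If $k\geq36\log d$, put $q:=6\log d/k\leq1/6$. Obtain a random $b\in E^n$ from $x^*$ by replacing each coordinate, independently with probability $q$, by a uniform element of $\{0,1\}$. By Odlyzko's lemma, $b$ lies in some $W_p$ with probability at most $d^2(1-q/2)^k\leq1/d$. Furthermore, $F-f\cdot b\geq0$ and
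\begin{equation*}
\E(F-f\cdot b)=qF-\tfrac q2f\cdot\one\leq\tfrac32qF.
\end{equation*}
By Markov's inequality, $f\cdot b\geq(1-3q)F$ with probability at least $1/2$. Some outcome $b_j$ therefore satisfies \eqref{eq:Invariant} and $D_j\geq(1-3q)D_{j-1}\geq e^{-6q}D_{j-1}$. Since $\sum_{k\leq n+1}1/k=O(\log d)$, these steps lose a total factor $d^{O(\log d)}$.

\emph{Small radii: special columns.}
For $k<36\log d$, we temporarily allow entries outside $E$. Put $T_1:=\lceil C_{\mathrm J}d^6\rceil$ and $T_k:=\lceil4d^{2/k}\rceil$ for $k\geq2$. Lemma~\ref{lem:Sieve} provides a column $b_j$ satisfying \eqref{eq:Invariant} whose coordinates have prescribed signs and absolute values in $\{1,\ldots,T_k\}$. For $j\leq n$, prescribe the signs of $f$. Then $D_j\geq\|f\|_1\geq D_{j-1}/R$. There are fewer than $36\log d$ such steps, so altogether
\begin{equation}
\label{eq:FinalDeterminant}
D_n\geq d^{-O(\log d)}\Delta(E^n).
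\end{equation}

\emph{Encoding the special columns.}
We remove the large entries by the usual binary encoding. Write a special column as $b=\sum_{s=0}^{w-1}2^s(b_s^+-b_s^-)$, where $w:=\lceil\log_2(T_k+1)\rceil$ and $b_s^\pm\in\{0,1\}^n$. Replace its variable by variables $z_s,x_s,x_s'$ for $0\leq s<w$. In the original rows, give them the columns $b_s^+$, $b_s^-$, and $0$. Add the equations
\begin{equation*}
z_s+x_s=0,\quad z_s+x_s'=0\quad(0\leq s<w),\qquad x_s+x_s'+z_{s+1}=0\quad(0\leq s<w-1).
\end{equation*}
They are equivalent to $z_s=-x_s=-x_s'=2^sz_0$, so the contribution to the original rows is $z_0b$. We have added $3w-1$ rows and as many columns, using only the coefficients $0$ and $1$. The kernel remains one-dimensional, and its primitive generator extends the old one.

The total number $N$ of added rows depends only on $d$, and
\begin{equation*}
N=\sum_{1\leq k<36\log d}O\Bigl(1+\frac{\log d}k\Bigr)=O(\log d\log\log d).
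\end{equation*}
Take $n:=d-N$. The encoded matrix lies in $E^{d\times(d+1)}$, and its primitive kernel vector has $\ell_1$-norm at least $D_n$. Repeated Laplace expansion gives $\Delta(E^d)\leq(dR)^N\Delta(E^n)\leq d^{6N}\Delta(E^n)$. Together with \eqref{eq:FinalDeterminant}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Cubes} (Lower Bounds)]
Suppose that a matrix has columns $a_i$ in a set $\calX=-\calX$ and that its kernel is spanned by a primitive integer vector $c$. Taking $|c_i|$ copies of $\sgn(c_i)a_i$ gives a zero-sum sequence. It is irreducible because every integer kernel vector is an integer multiple of $c$. Thus $\Dvp(\calX)\geq\|c\|_1$, and the bounds for $\calQ_d(R)$ follow from Proposition~\ref{prop:Lower} and \eqref{eq:CubeDeterminants}.

For the sign cube, let $B\in\{0,1\}^{(d-1)\times d}$ and $c$ be given by the proposition in dimension $d-1$. With $J$ denoting the all-ones matrix, the matrix
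\begin{equation*}
\begin{pmatrix}\one^\top&1\\J-2B&\one\end{pmatrix}
\end{equation*}
has columns in $\calS_d$, and its kernel is spanned by the primitive vector $(c,-\one^\top c)$. Apply \eqref{eq:CubeDeterminants} again.
\end{proof}

\subsection{Upper Bounds}

Zero-sum free sequences over a finite set can be arbitrarily long. The next theorem shows that their balanced length is bounded. It is proved in Appendix~\ref{app:Balanced}.

\begin{theorem}[Balanced length of zero-sum free sequences]
\label{thm:Balanced}
There is an absolute constant $C_0$ such that every zero-sum free sequence $A$ of integer vectors of rank $r$ satisfies
\begin{equation*}
\mu(A)\leq C_0(r+1)^9\Delta(A).
\end{equation*}
\end{theorem}

Let $A$ be any sequence in $\Z^d$, and suppose that $A_V$ is zero-sum free. Theorem~\ref{thm:Balanced} and Lemma~\ref{lem:ShortSum} give
\begin{equation}
\label{eq:Length}
|V|\leq\bigl(C_0(d+1)^9+(d+1)\|\sigma(V)\|_A\bigr)\Delta(A).
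\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:General} and Theorem~\ref{thm:Cubes} (Upper Bounds)]
Let $A$ be an irreducible zero-sum sequence over $\calX$, and let $V$ index all its terms but one. Then $A_V$ is zero-sum free, $\|\sigma(V)\|_A\leq1$, and $\Delta(A)\leq\Delta(\calX)$. Thus \eqref{eq:Length} proves Theorem~\ref{thm:General}. The bounds for the cubes follow from \eqref{eq:CubeDeterminants}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Proximity}]
By \eqref{eq:Index}, $\Delta(A)\leq\Delta$. A Graver basis element $g$ gives an irreducible sequence with $|g_i|$ copies of $\sgn(g_i)a_i$, so Theorem~\ref{thm:General} bounds $\|g\|_1$.

For proximity, we use the exchange argument of \cite{EW20}. Let $z$ be an optimal integer solution nearest to $x^*$ in $\ell_1$-norm. Form the sequence with $\lfloor|z_i-x_i^*|\rfloor$ copies of $\sgn(z_i-x_i^*)a_i$. A nonempty zero-sum subsequence would give a nonzero integer $g\in\ker A$ such that $x^*+g$ and $z-g$ lie coordinatewise between $x^*$ and $z$. Both points are feasible, so $c^\top g\geq0$, and $z-g$ would be a nearer integer optimum. Hence the sequence is zero-sum free.

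The vertex $x^*$ has at most $d$ fractional coordinates. So the sequence has length at least $\|z-x^*\|_1-d$, and its sum has $\|\cdot\|_A$-norm at most $d$. Adjoin the columns of $A$ to it and apply \eqref{eq:Length}, with $V$ indexing the original sequence.
\end{proof}

\appendix
\section{Balanced Length of Zero-Sum Free Sequences}
\label{app:Balanced}

We prove Theorem~\ref{thm:Balanced}. For an integer $n\geq2$, put
\begin{equation*}
\delta:=\frac1{200n},\qquad m:=\lceil30n\log_2n\rceil,\qquad\eta:=\frac\delta{8m},\qquad t:=C_1n^6.
\end{equation*}
Here $C_1$ is a positive integer, independent of $n$, chosen so large that
\begin{equation}
\label{eq:Constants}
e^{-4\eta^2t}<\frac14\Bigl(\frac\delta{tn}\Bigr)^n\qquad\text{for all }n\geq2.
\end{equation}
Such a choice exists because $4\eta^2t=\Omega(C_1n^2/\log^2n)$, whereas the logarithm of the right-hand side is $-\log4-n\log(200C_1n^8)$. We prove the theorem with $C_0:=4C_1$.

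Suppose that it fails. Choose a counterexample $A=(a_i)_{i\in I}$ with $\Delta:=\Delta(A)$ minimal and, subject to this, with minimal rank $r$. A zero-sum free sequence of rank zero is empty, so $r\geq1$. We may assume that $\Lambda(A)=\Z^r$. From now on, $n:=r+1$ and $\|\cdot\|:=\|\cdot\|_A$. Thus $\mu(A)>C_0n^9\Delta$.

Call a set $U\subseteq I$ a \emph{block} if
\begin{equation*}
|U|\leq n\Delta\qquad\text{and}\qquad\|\sigma(U)\|\leq2n.
\end{equation*}
Every set of at most $n$ indices is a block. Call $V\subseteq I$ \emph{rich} if $\mu(A_V)>C_0n^8(n-1)\Delta$. This implies $\mu(A_V)>C_0n^9\Delta/2$.

Let $\T:=\R^r/\Z^r$, with total volume one. Write $e(x):=\exp(2\pi ix)$, and let $\langle x\rangle$ be the distance from $x\in\R$ to the nearest integer. For $\theta\in\T$, put
\begin{equation*}
|\theta|:=\min\Bigl\{\max_{i\in I}|\ell\cdot a_i|:\ell\in\R^r\text{ represents }\theta\Bigr\}.
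\end{equation*}
Then $|\theta-\theta'|$ is a metric, and $\langle\theta\cdot g\rangle\leq|\theta|\,\|g\|$ for $g\in\Z^r$. For $0<\rho\leq1/2$, we have
\begin{equation}
\label{eq:Volume}
\vol\{\theta\in\T:|\theta|<\rho\}\geq\frac{(2\rho)^r}{r!\,\Delta}\geq\frac{(\rho/n)^n}\Delta.
\end{equation}
To see this, choose a basis $B$ with $|\det B|=\Delta$. By Cramer's rule, the coordinates of each $a_i$ in this basis lie in $[-1,1]$. The set $\{\ell\in\R^r:\|B^\top\ell\|_1<\rho\}$ therefore maps into the ball, and its volume is $(2\rho)^r/(r!\,\Delta)$. The map is injective because $\|B^\top y\|_1\geq1$ for all nonzero $y\in\Z^r$.

The \emph{minor arc} is $\minor:=\{\theta\in\T:|\theta|\geq4\delta\}$. We first show that, for each $\theta\in\minor$, a rich set has a block $U$ with $\theta\cdot\sigma(U)$ far from the integers. We then find one block that has this property on average. Finally, we combine $t$ such blocks into a zero-sum subsequence.

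\subsection{Blocks in Rich Sets}

\begin{lemma}[A chain of blocks]
\label{lem:Chain}
Every rich set $V$ contains nonempty blocks $P_1\subset\cdots\subset P_\Delta$ with pairwise distinct sums.
\end{lemma}

\begin{proof}
Choose $v\in[0,1]^V$ attaining $\mu(A_V)$ with at most $r$ fractional coordinates. Its support has at least $\mu(A_V)\geq\Delta$ elements. Order the support by applying Lemma~\ref{lem:Steinitz} to the vectors $v_ia_i$, and let $P_k$ consist of the first $k$ indices. Raising the fractional coefficients to one changes a partial sum by norm at most $r$. Hence $\|\sigma(P_k)\|\leq2r$. The sums are distinct because $A$ is zero-sum free.
\end{proof}

The next lemma is the only place where the minimality of $A$ is used.

\begin{lemma}[Detecting one character]
\label{lem:Detect}
If $V$ is rich and $\theta\in\minor$, then some block $U\subseteq V$ satisfies $\langle\theta\cdot\sigma(U)\rangle\geq\delta$.
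\end{lemma}

\begin{proof}
If $A_V$ had rank less than $r$, minimality would give $\mu(A_V)\leq C_0(n-1)^9\Delta$. If $\Delta(A_V)\leq\Delta/2$, it would give $\mu(A_V)\leq C_0n^9\Delta/2$. Both contradict richness. By \eqref{eq:Index}, it follows that $\Lambda(A_V)=\Z^r$ and that $A_V$ contains a basis $B$ with $|\det B|>\Delta/2$. By Cramer's rule, every $a_i$ with $i\in I$ has coordinates in $[-2,2]$ in this basis.

Suppose that no block has the required property. Fix a representative of $\theta$, again denoted by $\theta$. Since singletons are blocks, for each $i\in V$ there is $y_i\in\Z$ such that $\eps_i:=\theta\cdot a_i+y_i$ lies in $(-\delta,\delta)$. In fact,
\begin{equation}
\label{eq:SmallErrors}
\sum_{i\in U}|\eps_i|<2\delta\qquad\text{for all }U\subseteq V\text{ with }|U|\leq n.
\end{equation}
Indeed, add the positive $\eps_i$ with $i\in U$ one at a time. Every subset of $U$ is a block, so the partial sums avoid $[\delta,1-\delta]$. Each step is shorter than $\delta$, so they stay below $\delta$. The negative terms are treated in the same way.

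\emph{The new coordinate raises the rank.}
Suppose that some $\ell\in\R^r$ satisfies $\eps_i=\ell\cdot a_i$ for all $i\in V$. Then $\ell-\theta$ takes integer values on $\Lambda(A_V)=\Z^r$, so $\ell$ represents $\theta$. Expanding in the basis $B$ and using \eqref{eq:SmallErrors} gives $|\ell\cdot a_i|<4\delta$ for all $i\in I$. This contradicts $\theta\in\minor$.

Thus $\eps$, and hence also $y$, lies outside the row space of $A_V$. The sequence
\begin{equation*}
\widetilde A:=\bigl((a_i,y_i)\bigr)_{i\in V}
\end{equation*}
in $\Z^{r+1}$ therefore has rank $r+1=n$. It is zero-sum free because $A$ is.

\emph{The new coordinate lowers the determinant.}
Replacing the last row $y$ of $\widetilde A$ by $\eps$ adds a combination of the other rows, so it preserves all maximal minors. Expansion along this row and \eqref{eq:SmallErrors} show that $\Delta(\widetilde A)<2\delta\Delta<\Delta$. By minimality, the theorem holds for $\widetilde A$. Since $(n+1)^9\leq39n^9$ and $2\delta\leq1/200$,
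\begin{equation}
\label{eq:Lifted}
\mu(\widetilde A)\leq C_0(n+1)^9\cdot2\delta\Delta\leq\tfrac14C_0n^9\Delta.
\end{equation}

\emph{Constructing the block.}
Let $v$ attain $\mu(A_V)$, and write $v=\sum_c\alpha_cc$ with $\alpha_c\geq0$ and nonnegative circuits $c$ of $A_V$. The terms with $y\cdot c=0$ add up to a kernel vector of $\widetilde A$ in $[0,1]^V$. By \eqref{eq:Lifted} and richness, the other terms contribute more than $C_0n^9\Delta/4\geq n\Delta$ to $\|v\|_1$. By \eqref{eq:Circuit}, their coefficients sum to more than one.

The numbers $y\cdot c$ are integers. So, for some sign $s\in\{-1,1\}$, the circuits with $s\,y\cdot c\geq1$ have total coefficient at least $1/2$. Scale this part of the decomposition by a factor in $(0,1]$ to obtain a vector $w$ with $y\cdot w=s/2$. The scaled coefficients sum to at most $1/2$. Therefore
\begin{equation*}
w\in[0,1]^V,\qquad A_Vw=0,\qquad\eps\cdot w=s/2,\qquad\|w\|_1\leq n\Delta/2.
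\end{equation*}
By vertex rounding, we may also assume that $w$ has at most $n$ fractional coordinates. Then $U:=\{i\in V:w_i=1\}$ satisfies $|U|\leq n\Delta/2$ and $\|\sigma(U)\|\leq n$, so it is a block. Applying \eqref{eq:SmallErrors} to the fractional coordinates shows that $\sum_{i\in U}\eps_i$ is within $2\delta$ of $s/2$. Hence $\langle\theta\cdot\sigma(U)\rangle\geq1/2-2\delta\geq\delta$, a contradiction.
\end{proof}

\subsection{Averaging over the Minor Arc}

\begin{lemma}[Detecting characters on average]
\label{lem:Averaging}
Let $V$ be rich and let $\nu$ be a probability measure on $\minor$. Then some block $U\subseteq V$ satisfies
\begin{equation*}
\int\langle\theta\cdot\sigma(U)\rangle\,d\nu(\theta)\geq\eta.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\calG$ be the set of sums of blocks contained in $V$. By Lemma~\ref{lem:Chain}, $|\calG|\geq\Delta$. Suppose that $\int\langle\theta\cdot g\rangle\,d\nu<\eta$ for every $g\in\calG$. Put
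\begin{equation*}
q(\theta):=\frac1{|\calG|}\sum_{g\in\calG}\langle\theta\cdot g\rangle,\qquad\psi(\theta):=\frac1{|\calG|}\sum_{g\in\calG}e(\theta\cdot g).
\end{equation*}
The function $q$ is subadditive, $q(\theta)\leq2n|\theta|$, and $|\psi(\theta)-1|\leq2\pi q(\theta)$. We show that $\psi$ is large on too big a set.

Sample $\theta_1,\ldots,\theta_m$ independently from $\nu$. Let $g_j$ be the first element of $\calG$, in a fixed order, with $\langle\theta_j\cdot g_j\rangle\geq\delta$. It exists by Lemma~\ref{lem:Detect}. Put $Z_j:=\sum_{i\neq j}\langle\theta_i\cdot g_j\rangle$. Since $g_j$ depends only on $\theta_j$, we have $\E Z_j<m\eta=\delta/8$. Also $\E q(\theta_j)<\eta$. We can therefore fix an outcome with
\begin{equation*}
\sum_{j=1}^mq(\theta_j)+\frac1m\sum_{j=1}^mZ_j<\frac\delta4.
\end{equation*}
The set $J:=\{j:Z_j\leq\delta/2\}$ then has at least $m/2$ elements.

For $S\subseteq J$, put $\theta_S:=\sum_{j\in S}\theta_j$. If $j$ belongs to exactly one of $S$ and $S'$, then
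\begin{equation*}
2n|\theta_S-\theta_{S'}|\geq\langle(\theta_S-\theta_{S'})\cdot g_j\rangle\geq\delta-Z_j\geq\delta/2.
\end{equation*}
Thus the open balls of radius $\rho:=\delta/(8n)$ around the points $\theta_S$ are disjoint. On each of them, $q\leq\delta/4+2n\rho=\delta/2$, and hence $|\psi|\geq1/2$. Parseval's identity and \eqref{eq:Volume} give
\begin{equation*}
\frac1\Delta\geq\frac1{|\calG|}=\int_\T|\psi|^2\geq\frac{2^{m/2}}4\cdot\frac{(\rho/n)^n}\Delta.
\end{equation*}
It follows that $n^{15n}\leq2^{m/2}\leq4(1600n^3)^n\leq(3200n^3)^n$. This is false, since $n^{12}\geq4096$.
\end{proof}

\subsection{Constructing a Zero-Sum Subsequence}

\begin{proof}[Proof of Theorem~\ref{thm:Balanced}]
We continue with the minimal counterexample $A$ and show that it is not zero-sum free.

\emph{Deleting blocks preserves richness.}
Choose $v$ attaining $\mu(A)$ with at most $r$ fractional coordinates, and put $V_0:=\{i:v_i=1\}$. Then $|V_0|\geq\mu(A)-n$ and $\|\sigma(V_0)\|\leq n$. Suppose that $V$ is obtained from $V_0$ by deleting at most $t+2$ disjoint blocks contained in $V_0$. Then $|V|\geq\mu(A)-(t+3)n\Delta$ and $\|\sigma(V)\|\leq(2t+5)n$. Since $t\geq8$, Lemma~\ref{lem:ShortSum} gives
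\begin{equation*}
\mu(A_V)\geq\mu(A)-(3t+8)n^2\Delta\geq\mu(A)-4tn^2\Delta>C_0n^9\Delta-C_0n^8\Delta.
\end{equation*}
So $V$ is rich. This justifies each of the following choices.

\emph{Choosing the blocks.}
Use Lemma~\ref{lem:Chain} to choose a chain $P_1\subset\cdots\subset P_\Delta$ in $V_0$, and then a chain $P_1'\subset\cdots\subset P_\Delta'$ in $V_0\setminus P_\Delta$. The set $V_1:=V_0\setminus(P_\Delta\cup P_\Delta')$ has $\|\sigma(V_1)\|\leq5n$. Put
\begin{equation*}
\varphi(\theta):=\frac1\Delta\sum_{k=1}^\Delta e(\theta\cdot\sigma(P_k)),\qquad\varphi'(\theta):=\frac1\Delta\sum_{k=1}^\Delta e(\theta\cdot\sigma(P_k')).
\end{equation*}
We next choose disjoint blocks $U_1,\ldots,U_t\subseteq V_1$ with sums $g_1,\ldots,g_t$, keeping track of
\begin{equation*}
E_j:=\int_\minor|\varphi(\theta)\varphi'(\theta)|\prod_{i=1}^j|\cos(\pi\theta\cdot g_i)|\,d\theta.
\end{equation*}
The sums within each chain are distinct, so Cauchy--Schwarz and Parseval's identity give $E_0\leq1/\Delta$.

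If $E_{j-1}=0$, take $U_j:=\varnothing$. Otherwise, normalize the integrand of $E_{j-1}$ to a probability measure on $\minor$, and apply Lemma~\ref{lem:Averaging} to $V_1\setminus(U_1\cup\cdots\cup U_{j-1})$ to obtain $U_j$. The inequality $|\cos(\pi x)|\leq1-4\langle x\rangle^2$ and Cauchy--Schwarz give $E_j\leq(1-4\eta^2)E_{j-1}$. Hence
\begin{equation}
\label{eq:MinorArc}
E_t\leq e^{-4\eta^2t}/\Delta.
\end{equation}

\emph{Centering.}
Let $W:=V_1\setminus(U_1\cup\cdots\cup U_t)$. Vertex rounding of $\frac12\one\in[0,1]^W$ gives a set $U_0\subseteq W$ with $\|\sigma(U_0)-\frac12\sigma(W)\|\leq n$. The vector
\begin{equation*}
h:=\sigma(U_0)+\frac12\sum_{j=1}^tg_j=\sigma(U_0)-\frac12\sigma(W)+\frac12\sigma(V_1)
\end{equation*}
therefore has norm at most $4n$.

Choose $k,k'\in\{1,\ldots,\Delta\}$ and $\xi_1,\ldots,\xi_t\in\{0,1\}$ uniformly and independently, and form the disjoint union
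\begin{equation*}
S:=P_k\cup P_{k'}'\cup U_0\cup\bigcup_{j:\,\xi_j=1}U_j.
\end{equation*}
This set is always nonempty. Its sum is
\begin{equation*}
\sigma(S)=x+\sum_{j=1}^t\Bigl(\xi_j-\frac12\Bigr)g_j,\qquad x:=\sigma(P_k)+\sigma(P_{k'}')+h,\qquad\|x\|\leq8n.
\end{equation*}

\emph{Fourier inversion.}
Put $\Phi(\theta):=\E\,e(\theta\cdot\sigma(S))$, so that $\Prob(\sigma(S)=0)=\int_\T\operatorname{Re}\Phi$. By independence, $\int_\minor|\Phi|=E_t$. For $\theta\notin\minor$, choose a representative $\ell$ with $\max_i|\ell\cdot a_i|=|\theta|<4\delta$. Then
\begin{equation*}
\operatorname{Re}\Phi(\theta)=\E\bigl[\cos(2\pi\ell\cdot x)\bigr]\prod_{j=1}^t\cos(\pi\ell\cdot g_j).
\end{equation*}
Since $|\ell\cdot x|\leq32n\delta<1/6$, the expectation is at least $1/2$. Since $|\ell\cdot g_j|\leq8n\delta<1/2$, every factor of the product is positive. If moreover $|\theta|<\delta/t$, then $|\ell\cdot g_j|\leq1/(100t)$, and the product is at least $1-\pi/100\geq1/2$. Thus $\operatorname{Re}\Phi$ is nonnegative outside $\minor$ and at least $1/4$ on the ball $|\theta|<\delta/t$. By \eqref{eq:Volume}, \eqref{eq:MinorArc}, and \eqref{eq:Constants},
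\begin{equation*}
\Prob(\sigma(S)=0)\geq\frac1\Delta\biggl(\frac14\Bigl(\frac\delta{tn}\Bigr)^n-e^{-4\eta^2t}\biggr)>0.
\end{equation*}
So $A$ has a nonempty zero-sum subsequence. This contradiction proves the theorem.
\end{proof}

\begin{thebibliography}{PGTM26}

\bibitem[AF88]{AF88}
N.~Alon and G.~Freiman. On sums of subsets of a set of integers. \emph{Combinatorica}, 8:297--306, 1988.

\bibitem[AGP94]{AGP94}
W.~R. Alford, A.~Granville, and C.~Pomerance. There are infinitely many Carmichael numbers. \emph{Annals of Mathematics}, 139:703--722, 1994.

\bibitem[AV97]{AV97}
N.~Alon and V.~H. V\~u. Anti-Hadamard matrices, coin weighing, threshold gates, and indecomposable hypergraphs. \emph{Journal of Combinatorial Theory, Series A}, 79:133--160, 1997.

\bibitem[BG14]{BG14}
N.~R. Baeth and A.~Geroldinger. Monoids of modules and arithmetic of direct-sum decompositions. \emph{Pacific Journal of Mathematics}, 271:257--319, 2014.

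\bibitem[BOS13]{BOS13}
R.~P. Brent, J.~H. Osborn, and W.~D. Smith. Lower bounds on maximal determinants of $\pm1$ matrices via the probabilistic method. arXiv:1211.3248, 2013.

\bibitem[Cha02]{Cha02}
M.-C. Chang. A polynomial bound in Freiman's theorem. \emph{Duke Mathematical Journal}, 113:399--419, 2002.

\bibitem[CHMZ26]{CHMZ26}
L.~Chen, T.~Hu, Y.~Mao, and G.~Zhang. Dense subset sum in multi-dimension. arXiv:2607.10343, 2026.

\bibitem[EW20]{EW20}
F.~Eisenbrand and R.~Weismantel. Proximity results and faster algorithms for integer programming using the Steinitz lemma. \emph{ACM Transactions on Algorithms}, 16:5:1--5:14, 2020.

\bibitem[GP25]{GP25}
B.~Girard and A.~Plagne. The Davenport constant of balls and boxes. arXiv:2510.20412, 2025.

\bibitem[GS80]{GS80}
V.~S. Grinberg and S.~V. Sevastyanov. The value of the Steinitz constant. \emph{Functional Analysis and Its Applications}, 14:125--126, 1980.

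\bibitem[Iwa78]{Iwa78}
H.~Iwaniec. On the problem of Jacobsthal. \emph{Demonstratio Mathematica}, 11:225--231, 1978.

\bibitem[KLP17]{KLP17}
G.~Kuperberg, S.~Lovett, and R.~Peled. Probabilistic existence of regular combinatorial structures. \emph{Geometric and Functional Analysis}, 27:919--972, 2017.

\bibitem[KOW26]{KOW26}
S.~Kuhlmann, T.~Oertel, and N.~Wengiel. Davenport constants of high-dimensional integer sets. arXiv:2611.14140, 2026.

\bibitem[KX26]{KX26}
S.~Kuhlmann and L.~Xu. Sharp proximity bounds for integer programs with few rows. arXiv:2611.14052, 2026.

\bibitem[LPSX20]{LPSX20}
J.~Lee, J.~Paat, I.~Stallknecht, and L.~Xu. Improving proximity bounds using sparsity. arXiv:2001.04659, 2020.

\bibitem[LPSX21]{LPSX21}
J.~Lee, J.~Paat, I.~Stallknecht, and L.~Xu. Polynomial upper bounds on the number of differing columns of $\Delta$-modular integer programs. arXiv:2105.08160, 2021.

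\bibitem[NW22]{NW22}
H.~H. Nguyen and M.~M. Wood. Random integral matrices: universality of surjectivity and the cokernel. \emph{Inventiones Mathematicae}, 228:1--76, 2022.

\bibitem[Odl88]{Odl88}
A.~M. Odlyzko. On subspaces spanned by random selections of $\pm1$ vectors. \emph{Journal of Combinatorial Theory, Series A}, 47:124--133, 1988.

\bibitem[Onn10]{Onn10}
S.~Onn. \emph{Nonlinear Discrete Optimization: An Algorithmic Theory}. European Mathematical Society, 2010.

\bibitem[Ope26]{Ope26}
OpenAI. The Euclidean Steinitz--Bergstr\"om theorem. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[PGTM26]{PGTM26}
E.~Pribytkova, D.~Gribanov, D.~Taletskii, and S.~Moiseev. On the column number of Delta-modular matrices: an $O(m^2\Delta)$ bound via the shifted Heller constant. arXiv:2608.06215, 2026.

\bibitem[PS87]{PS87}
A.~Paz and C.-P. Schnorr. Approximating integer lattices by lattices with cyclic factor groups. In \emph{Automata, Languages and Programming (ICALP 1987)}, pages 386--393. Springer, 1987.

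\bibitem[PT15]{PT15}
A.~Plagne and S.~Tringali. The Davenport constant of a box. \emph{Acta Arithmetica}, 171:197--219, 2015.

\end{thebibliography}

\end{document}
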